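# Bootstrapping Hitting Sets from a Single Saved Point, with a Near-Optimal Exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** A grid of $(d+1)^k$ points hits every nonzero $k$-variate polynomial of individual degree at most $d$. We study what follows from an explicit improvement on the grid when the number of variables is constant. For algebraic formulas, branching programs and circuits, in every characteristic, we prove the following.

- Saving a single point of the grid for size $d^{1+\delta}$, for some constants $k$ and $\delta>0$, is equivalent to having explicit hitting sets of polynomial size in any number of variables.
- Explicit hitting sets of size $s^{n-\epsilon}$ for $n$ variables and size $s$ give explicit hitting sets of size $s^{O(g\log\log g)}$ for $s$ variables and size $s$, where $g=n^2/\epsilon$.

The proofs apply to every model with a few closure properties. In that generality, we show that the exponent is optimal up to the factor $\log\log g$.

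Kumar, Saptharishi and Tengse obtained size $s^{\exp(\exp(O(\log^*s)))}$ from the second hypothesis. Guo, Kumar, Saptharishi and Solomon obtained polynomial size from one saved point, for general circuits in characteristic zero.

## 1 Introduction

An algebraic circuit builds a polynomial from variables and field constants by additions and multiplications. Formulas and algebraic branching programs (ABPs) are its two best-studied restrictions. Superpolynomial lower bounds are open for all three models, and so is deterministic identity testing. This paper concerns the quantitative relation between these problems.

Throughout, $\mathbb F$ is a field of characteristic zero or an algebraically closed field of characteristic $p$. For a fixed model, $\mathcal C(m,s)$ is the class of $m$-variate polynomials whose size and degree are at most $s$.

### 1.1 Polynomial Identity Testing

A *hitting set* for a class is a set of points on which no nonzero member vanishes identically. It gives a blackbox identity test for the class. We call a family of hitting sets or polynomials *explicit* if it can be written down in time polynomial in its index ($s$ or $d$). Coordinates and coefficients lie in $\mathbb Q$ or in a finite field. The baseline is the following standard fact.

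**Lemma 1.1.** If $\Omega\subseteq\mathbb F$ has $d+1$ elements, then $\Omega^k$ is a hitting set for the $k$-variate polynomials of individual degree at most $d$.

A nonzero polynomial that vanishes on a hitting set lies outside the class, so small hitting sets give lower bounds [HS80, Agr05]. Conversely, Kabanets and Impagliazzo [KI04] used the Nisan–Wigderson generator [NW94] to turn lower bounds into hitting sets.

### 1.2 Bootstrapping

Agrawal, Ghosh and Saxena [AGS19] discovered that alternating these two implications amplifies weak hitting sets. Kumar, Saptharishi and Tengse [KST23] showed that size $s^{n-\epsilon}$ for $\mathcal C(n,s)$ already gives size $s^{\exp(\exp(O(\log^*s)))}$ for $\mathcal C(s,s)$, in each of the three models.

For circuits in characteristic zero, Guo, Kumar, Saptharishi and Solomon [GKSS22] reached polynomial size from a saving of one point. They note that their proof does not cover formulas or ABPs. In positive characteristic, Andrews [And20] derived the bound of [KST23] from constant-variate circuit lower bounds.

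Our main theorem starts from one saved point in all these models and in every characteristic, and it controls the final exponent. The *natural models* in its statement (Definition 2.1) include formulas, ABPs and circuits.

**Theorem 1.2 (Bootstrapping to polynomial size).** Fix a natural model, and assume one of the following.

**(a)** For constants $n$ and $0<\epsilon<n$, and all large $s$, the class $\mathcal C(n,s)$ has an explicit hitting set of size at most $s^{n-\epsilon}$. In this case put $g=n^2/\epsilon$.

**(b)** For constants $k$ and $0<\delta\le1$, and all large $d$, the members of $\mathcal C(k,d^{1+\delta})$ of individual degree at most $d$ have an explicit hitting set of size at most $(d+1)^k-1$. In this case put $g=k/\delta$ in characteristic zero, and $g=k^2/\delta$ otherwise.

Then, for all large $s$, the class $\mathcal C(s,s)$ has an explicit hitting set of size
$$s^{O(g\log\log g)}.$$
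The implied constant is absolute, and $g$ is replaced by $16$ if it is smaller.

Explicitness is used only to bound the running time, so the theorem remains true if that word is deleted from both the hypothesis and the conclusion. In this form it is nearly tight.

**Theorem 1.3 (Limits of bootstrapping).** Let $0<\gamma<n(n-1-\epsilon)/\epsilon$. There is a natural model in which hitting sets of the size required in (a) exist, but every hitting set for $\mathcal C(s,s)$ has size at least $s^{\gamma-o(1)}$. The same holds for (b) when $0<\gamma<(k-1-\delta)/\delta$.

Thus, for $\epsilon\le(n-1)/2$, the best exponent valid for all natural models lies between $g/4$ and $O(g\log\log g)$, where $g=n^2/\epsilon$. The same bounds hold under (b) in characteristic zero, with $g=k/\delta$, for $k\ge2$ and $\delta\le1/2$. We do not close the remaining $\log\log g$ gap. Theorem 1.3 also leaves room for arguments specific to one model.

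The proof shows that the hypotheses are necessary as well as sufficient.

**Corollary 1.4.** In every natural model, the following are equivalent.

1. Hypothesis (a) holds for some $n$ and $\epsilon$.
2. Hypothesis (b) holds for some $k$ and $\delta$.
3. For some $k$ and $0<\delta\le 1$, and all large $d$, there is an explicit $k$-variate polynomial of individual degree at most $d$ and size greater than $d^{1+\delta}$.
4. The class $\mathcal C(s,s)$ has explicit hitting sets of polynomial size.

### 1.3 Proof overview

We extract one hard polynomial from the hypothesis and use it in three ways.

- **Reducing to very few variables.** Three applications of the Kabanets–Impagliazzo generator leave $O((\log\log\log s)^2)$ variables.

- **Reducing to constantly many variables.** A constant-size universe contains only constantly many sets, so an ordinary design cannot perform this step. Instead, we distribute the binary digits of each exponent of the hard polynomial among several variables, in a different way for each output. For each output, a monomial substitution reassembles the hard polynomial there and makes all other outputs sparse. The arithmetic idea comes from *interference alignment* in information theory [CJ08, MOMK14].

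- **Hitting constantly many variables.** If a design-based generator fails, then the hard polynomial is not much harder than its restrictions, and we try those instead. This recursion follows Impagliazzo, Shaltiel and Wigderson [ISW06]. It has $O(\log\log g)$ levels.

**Why the exponent is nearly linear.** A polynomial guaranteed to be hard for size $s^{O(1)}$ has $s^{O(g)}$ monomials. If we charged for all these monomials, each composition would multiply the exponent by $g$. Instead, we discard monomials until the polynomial is only just hard enough, much as in the usual proof of a size hierarchy. Its size is then $s^{O(1)}$ with an absolute exponent, after a Frobenius power if necessary. We cannot tell when to stop discarding, so we try all possibilities. This only adds $O(g)$ to the final exponent.

**Similarities and differences with earlier proofs.** The first step follows [AGS19, KST23], but those proofs repeat it $O(\log^*s)$ times, with a loss each time. The proof in [GKSS22] avoids repeated composition, but reconstructs the hard polynomial in many sequential rounds, which formulas cannot afford. The number of rounds in our reconstruction does not depend on $s$. To extract roots we use Furstenberg's identity [Fur67], following Bhattacharjee, Kumar, Rai, Ramanathan, Saptharishi and Saraf [BKR+25].

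**The strength of the hypothesis.** For $k\ge2$, hypothesis (b) holds unconditionally with $\delta=0$, since $\binom{d+k}{k}$ grid points suffice for total degree $d$. Any $\delta>0$ gives a complete derandomization.

For circuits, a lower bound of $d^\delta$ gates is enough, as in [GKSS22]. Take $d=\lceil R^{3/\delta}\rceil$ and write the exponents in base $R$, with one variable for each digit. The resulting polynomial has $O(k/\delta)$ variables and individual degree below $R$. By repeated squaring it needs more than $R^2$ gates, so Corollary 1.4 applies.

## 2 Preliminaries

### Notation

- Logarithms are binary unless a base is shown. By decreasing them slightly, we may take $\epsilon$ and $\delta$ to be rational in the upper bounds.
- A *Frobenius power* is one of $1,p,p^2,\dots$ in characteristic $p$, and is $1$ in characteristic zero. The largest Frobenius power not exceeding $E$ is $q_E$.
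- An *$r$-restriction* of a polynomial is obtained by fixing all but at most $r$ of its variables to constants. The remaining variables may be renamed.

### 2.1 Algebraic models of computation

The following is a variant of the notion in [KST23].

**Definition 2.1.** A *natural model* assigns a size $L(f)\ge1$ to every polynomial $f$ over $\mathbb F$, subject to three conditions.

1. $L(f)\ge\deg f$, and $L(f)$ is at most the number of leaves in any formula for $f$.
2. $L(C(f_1,\dots,f_m))\le L(C)\cdot\max_jL(f_j)$.
3. In characteristic $p$, raising all coefficients to the $p$-th power leaves the size unchanged.

For formulas we count leaves. For ABPs we count edges, each labelled by a variable or a constant. For circuits we take the larger of the degree and one plus the number of fan-in-two gates. All three are natural. For circuits, the second condition holds because $s-1$ gates feeding one output read at most $s$ variables. Other standard size conventions affect only the implied constant in Theorem 1.2.

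A polynomial map $G=(G_1,\dots,G_m)$ is a *generator* for $\mathcal C(m,s)$ if $C\circ G\ne0$ for every nonzero $C$ in the class. We write $L(G)=\max_jL(G_j)$.

**Observation 2.2.** Let $q$ be a Frobenius power.

1. Substituting constants or variables for variables does not increase size. Also, $L(f^a)\le aL(f)$ for every integer $a\ge1$.
2. A polynomial with at most $M\ge1$ monomials and degree less than an integer $D\ge1$ has size at most $MD$. A linear combination of $M$ polynomials of size at most $s$ has size at most $2Ms$.
3. $L(C(f_1,\dots,f_m)^q)\le L(C)\cdot\max_jL(f_j^q)$.
4. If $G$ is a generator for $\mathcal C(m,s)$, then so is $G^q=(G_1^q,\dots,G_m^q)$.

*Proof.* The first two parts follow from the obvious formulas and the composition rule. For the other two, let $C^{(q)}$ be $C$ with its coefficients raised to the $q$-th power. Then $C(f_1,\dots,f_m)^q=C^{(q)}(f_1^q,\dots,f_m^q)$, and $C\mapsto C^{(q)}$ is a size-preserving bijection. ∎

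### 2.2 Combinatorial designs

An $(\ell,k,r)$ *design* is a sequence of $k$-element subsets of $[\ell]$ whose pairwise intersections have size at most $r$. We need two standard constructions.

**Lemma 2.3.**

1. If $k$ is a power of two and $1\le r\le k$, there is an explicit $(k^2,k,r-1)$ design with any number $m\le k^r$ of sets.
2. Let $K$ be a sufficiently large integer and $1\le k\le K$. There is a $(17K,k,r)$ design with $K^7$ sets and $r=\max(k^2/2K,\,K^{1/4})$. If $k\le K^{1/4}$, one can take $r=28\le K^{1/4}$.

*Proof.* For the first part, use graphs of polynomials of degree less than $r$ over the field with $k$ elements [NW94].

For the second, take $k$ disjoint blocks of size $w=\lceil16K/k\rceil$. Form each set by choosing one random element from each block. Two sets share at least $j$ elements with probability at most
$$\binom kjw^{-j}\le\left(\frac{3k^2}{16Kj}\right)^j.$$
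For $j=\lceil\max(k^2/2K,K^{1/4})\rceil$, this is at most $2^{-K^{1/4}}<K^{-14}$. For $k\le K^{1/4}$ and $j=29$, it is again less than $K^{-14}$. A union bound over pairs finishes the proof. ∎

### 2.3 Hardness-randomness connections

An *annihilator* of $f(\mathbf z)$ is a nonzero polynomial $A(\mathbf z,x)$ with $A(\mathbf z,f(\mathbf z))=0$. We call $f$ *$B$-hard* if it has no annihilator of size at most $B$.

**Lemma 2.4 (Hybrid argument [KI04]).** Suppose $C\ne0$ and $C(G_1(\mathbf y),\dots,G_m(\mathbf y))=0$.

1. For some $i$ and some constants $a_j$, the polynomial $C(G_1,\dots,G_{i-1},x,a_{i+1},\dots,a_m)$ is an annihilator of $G_i$.
2. Suppose also that $G_j=f(\mathbf y|_{S_j})$ for an $(\ell,k,r)$ design $S_1,\dots,S_m$. Then $f$ has an annihilator $C(h_1,\dots,h_m)$ in which each $h_j$ is $x$, a constant, or an $r$-restriction of $f$.

*Proof.* Substitute $G_1,G_2,\dots$ into $C$ one at a time, and let $i$ be the first step that gives zero. In the polynomial just before that step, fix $x_{i+1},\dots,x_m$ to constants that keep it nonzero. For the second part, fix the $\mathbf y$-variables outside $S_i$ in the same way. ∎

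The next lemma is essentially from [BKR+25]. We prove it because we need linear dependence on the size, together with the extra power $q'$.

**Lemma 2.5 (Extracting a root).** There is an absolute integer constant $c_0$ with the following property. Let $A$ be an annihilator of $f$, and let both have degree at most an integer $E\ge2$. For every Frobenius power $q'$,
$$L(f^{q_Eq'})\le E^{c_0}\,L(A^{q'}).$$

*Proof.* Write $A=(x-f)^eU$ with $U(\mathbf z,f)\ne0$. Write $e=qe'$, where $q\le E$ is a Frobenius power and $e'\ne0$ in $\mathbb F$. We claim that
$$f^q=\Phi(A_1,\dots,A_M),\tag{1}$$
where $\Phi$ has a formula of size $E^{O(1)}$, and each $A_i$ arises from $A$ by substituting a constant for $x$ and an affine function of $z_l$ for each $z_l$. Given the claim, Observation 2.2 yields $L(f^{qq'})\le E^{O(1)}L(A^{q'})$. Raising to the power $q_E/q$ then proves the lemma.

The claim is unaffected by translating $\mathbf z$ and $x$. We may therefore assume that $f(\mathbf 0)=0$ and $u:=U(\mathbf 0,0)\ne0$. Let $A'$ and $U'$ be the coefficients of $w^q$ in $A(\mathbf z,x+w)$ and $U(\mathbf z,x+w)$. Since $(x+w-f)^e=(x^q-f^q+w^q)^{e'}$, we have
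$$\frac{A'}A=\frac{e'}{x^q-f^q}+\frac{U'}U.$$

Substitute $\tau x\mathbf z$ for $\mathbf z$. The polynomial $f(\tau x\mathbf z)$ is divisible by $\tau x$. Hence $A(\tau x\mathbf z,x)=ux^e(1-W)$ for a polynomial $W\in\langle\tau,x\rangle$. In $\mathbb F[\mathbf z][[\tau,x]][x^{-1}]$ we obtain
$$u^{-1}x^{-e}A'(\tau x\mathbf z,x)\sum_{i\ge0}W^i=e'\sum_{i\ge0}f(\tau x\mathbf z)^{qi}x^{-q(i+1)}+\frac{U'}{U}(\tau x\mathbf z,x).$$
Give $\tau^jx^{j'}$ the weight $j'-j$. All terms of $f(\tau x\mathbf z)$ have weight zero, and all terms of the last summand have nonnegative weight. So the part of weight $-2q$ is $e'f(\tau x\mathbf z)^qx^{-2q}$. Adding up its coefficients gives
$$ue'f^q=\sum_{j=0}^{qE}[\tau^jx^{j-2q+e}]\,\Psi,\qquad\text{where }\ \Psi=A'(\tau x\mathbf z,x)\sum_{i=0}^{3E^2}W^i.$$
The truncation is valid because the extracted monomials have degree at most $3E^2$.

The polynomial $\Psi$ has degree $O(E^3)$ in $\tau,x$. By interpolation, $f^q$ is a linear combination of $O(E^6)$ specializations of $\Psi$ at pairs $(\tau,x)=(\eta,\xi)$ with $\xi\ne0$. At such a pair,
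$$W=1-u^{-1}\xi^{-e}A(\eta\xi\mathbf z,\xi).$$
Also, $A'(\eta\xi\mathbf z,\xi)$ is a linear combination of $E+1$ polynomials $A(\eta\xi\mathbf z,\xi')$ with $\xi'\in\mathbb F$. This proves (1). ∎

Put $c=c_0+4$.

**Corollary 2.6.** Let $B\ge2$ be an integer, and let all the polynomials $f,f_i$ below have degree at most $B$.

1. If $f$ is not $B$-hard, then $L(f^{q_B})\le B^{c_0+1}$.
2. If $f=f_1+\dots+f_\sigma$ is $B^c$-hard and $\sigma\le B$, then some $f_i$ is $B$-hard.

*Proof.* The first part is Lemma 2.5 with $q'=1$. If no $f_i$ is $B$-hard, then by the first part and Observation 2.2(3), the annihilator $(x-f_1-\dots-f_\sigma)^{q_B}$ has size at most $2(\sigma+1)B^{c_0+1}\le B^c$. ∎

We now isolate what is needed from the hypotheses of Theorem 1.2.

**Definition 2.7.** A *$(g,S)$-source* is a polynomial $P$ in $k\le g$ variables, together with a bound $d\ge1$ on its individual degree, such that
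$$(d+1)^k\le S^g\qquad\text{and}\qquad L(P^q)>dS\ \text{ for every Frobenius power }q\le S.$$

**Lemma 2.8.** Under either hypothesis of Theorem 1.2, there are explicit $(O(g),S)$-sources for all large $S$. Item 3 of Corollary 1.4 may be used in place of (b).

*Proof.* Assume (a). Put $u=\lceil S^{n/\epsilon}\rceil$ and $d=\lfloor u^{1-\epsilon/n}\rfloor$. Since $(d+1)^n>u^{n-\epsilon}$, linear algebra finds a nonzero $P$ of individual degree at most $d$ that vanishes on the hitting set for $\mathcal C(n,u)$. Every power of $P$ vanishes there too, so $L(P^q)>u\ge dS$. Moreover, $(d+1)^n\le4^nS^{n^2/\epsilon-n}\le S^{n^2/\epsilon}$.

Under (b), the same linear algebra gives explicit $k$-variate polynomials $P_d$ of individual degree at most $d$ with $L(P_d)>d^{1+\delta}$. This is item 3 of Corollary 1.4. In characteristic zero, $P_d$ with $d=\lceil S^{1/\delta}\rceil$ is a $(2k/\delta,S)$-source.

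In characteristic $p$, put $d=\lceil S^{(k+3)/\delta}\rceil$ and $\bar q=q_S$. Group the exponents by their residues, as in [And20], to write
$$P_d=\sum_{\mathbf e\in\{0,\dots,\bar q-1\}^k}\mathbf x^{\mathbf e}\,T_{\mathbf e}(\mathbf x)^{\bar q}.$$
Define $P(\mathbf w,\mathbf x)=\sum_{\mathbf e}\mathbf w^{\mathbf e}T_{\mathbf e}(\mathbf x)$, which has $2k$ variables and individual degree at most $d$. Let $\ell_\alpha$ be the Lagrange basis polynomials of a grid $\Omega^k$ with $|\Omega|=\bar q$. Then
$$P_d=\sum_{\alpha\in\Omega^k}\ell_\alpha(\mathbf x)\,P(\alpha^{1/\bar q},\mathbf x)^{\bar q}.$$
Suppose $L(P^q)\le dS$ for a Frobenius power $q\le S$. Then $L(P^{\bar q})\le dS^2$. Since also $L(\ell_\alpha)\le2k\bar q+1\le dS^2$, we get $L(P_d)\le2S^k\cdot dS^2\le d^{1+\delta}$, a contradiction. Thus $P$ is a $(4k(k+3)/\delta,S)$-source. ∎

## 3 Bootstrapping Hitting Sets

After multiplying $g$ by an absolute constant, we may assume that $g\ge16$ and that explicit $(g,S)$-sources exist. Put $c_1=13c^2+1$ and $c_2=3c_0+30$. For an integer $K$, let
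$$\lambda=\lceil\log\log K\rceil+1,\qquad b=c_1^5\bigl(13c+c_2(\lambda+1)\bigr).$$
Since $b=O(\log\log K)$, we can fix $K=O(g\log\log g)$ such that $K\ge g(1+b)$, $K\ge23$, and Lemma 2.3(2) applies.

From now on, $s$ is sufficiently large in terms of $K$. We set $S=s^b$ and fix a $(g,S)$-source $P$. The letter $\sigma$ denotes one of the numbers
$$\sigma_j=s^{c_1^j}\qquad(0\le j\le5),$$
and $B=\sigma^{13}$. The choice of $b$ ensures that $B^c\le S$ and $\sigma^{c_2(\lambda+1)}\le S$.

For an integer $R\ge2$, define $P^{[R]}$ by writing the exponents of $P$ in base $R$ and giving each digit its own variable. It has individual degree less than $R$ and at most $g+g\log_RS$ variables. Substituting monomials of degree at most $d$ recovers $P$. Consequently:

- **(P1)** $P^{[R]}$ has at most $s^K$ monomials. If $R^r\ge s$ for an integer $r\ge1$, it has at most $Kr$ variables.
- **(P2)** $L\bigl((P^{[R]})^q\bigr)>S$ for every Frobenius power $q\le S$. By Corollary 2.6(1), $P^{[R]}$ is $B$-hard whenever its degree is at most $B$.

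We add unused variables freely. A *reduction from $m$ to $\ell$ variables at size $\sigma$* is a list of at most $\sigma^{3K}$ polynomial maps $\mathbb F^\ell\to\mathbb F^m$, at least one of which is a generator $G$ for $\mathcal C(m,\sigma)$ with $L(G)\le B^{c^2}$. Composition with this $G$ sends nonzero members of $\mathcal C(m,\sigma)$ to nonzero members of $\mathcal C(\ell,\sigma^{c_1})$.

The objects in the next three lemmas can all be computed from $P$ in polynomial time (Section 4.1).

**Lemma 3.1 (Polylogarithmically many variables).** For $2\le m\le s$, there is a reduction from $m$ to $4K^2\lceil\log m\rceil^2$ variables at size $\sigma$.

**Lemma 3.2 (Constantly many variables).** If $K(K+m)\le\log\log s$, there is a reduction from $m$ to $K2^{K^2}$ variables at size $\sigma$.

**Lemma 3.3 (The final hitting set).** The class $\mathcal C(K^7,\sigma)$ has a hitting set of size at most $2^K\sigma^{36K}$.

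We first deduce the main results from these lemmas.

*Proof of Theorem 1.2.* Start with $m_0=s$ variables, and apply Lemma 3.1 at sizes $\sigma_0,\sigma_1,\sigma_2$. This leaves $m_3=O_K((\log\log\log s)^2)$ variables. For large $s$, Lemma 3.2 now applies at size $\sigma_3$ and leaves $m_4=K2^{K^2}$ variables. One more application of Lemma 3.1, at size $\sigma_4$, leaves $m_5\le16K^6\le K^7$ variables.

Let $H$ be the hitting set from Lemma 3.3 at size $\sigma_5$. Output all points
$$G^{(0)}\circ G^{(1)}\circ G^{(2)}\circ G^{(3)}\circ G^{(4)}(\mathbf a),$$
where $\mathbf a\in H$ and $G^{(j)}$ ranges over the list used at size $\sigma_j$.

For one choice of the five maps, composition sends every nonzero member of $\mathcal C(s,s)$ to a nonzero member of $\mathcal C(K^7,\sigma_5)$. The output is therefore a hitting set. Its size is at most
$$2^K\sigma_5^{36K}\prod_{j=0}^4\sigma_j^{3K}=s^{O(K)}=s^{O(g\log\log g)},$$
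because $c_1$ is an absolute constant. ∎

*Proof of Corollary 1.4.* The preceding proof uses only a source. By Lemma 2.8, each of items 1–3 therefore implies item 4. Conversely, suppose $\mathcal C(s,s)$ has explicit hitting sets of size $s^\gamma$. Projecting them onto the first few coordinates gives item 1 with $n>\gamma+1$ and $\epsilon=1$, and item 2 with $k>2\gamma$ and $\delta=1$. The proof of Lemma 2.8 showed that item 2 implies item 3. ∎

### 3.1 Proofs of the bootstrapping lemmas

To *cut* a polynomial with $N$ terms, list the terms lexicographically and divide them into $\sigma$ consecutive groups of at most $\lceil N/\sigma\rceil$ terms. The sums of the groups are its *pieces*.

If $N\le s^K$, then after $K$ successive cuts at most one term remains. A polynomial $f$ with at most one term and degree below $\sigma^3$ is not $B$-hard, as the annihilator $x-f$ shows. This will bound the length of the processes in the next two proofs.

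*Proof of Lemma 3.1.* Put $r=\lceil\log m\rceil$ and $R=\lceil s^{1/r}\rceil$. Then $2\le R\le s$ and $R^{r-1}\le2^{r-1}s\le s^2$. Let $k$ be a power of two with $Kr\le k<2Kr$. By (P1), we may regard $P^{[R]}$ as $k$-variate. Its degree is less than $\sigma^2$, so it is $B$-hard by (P2).

**Adjusting the hardness.** Start with $f=P^{[R]}$. As long as $f$ is $B^c$-hard, cut it and replace it by a $B$-hard piece, using Corollary 2.6(2). The process stops after fewer than $K$ cuts. The final $f$ is $B$-hard but not $B^c$-hard. By Corollary 2.6(1), we have $L(f^q)\le B^{c^2}$ for $q=q_{B^c}$.

**Variable reduction.** Take a $(k^2,k,r-1)$ design $S_1,\dots,S_m$, and let $G=(f(\mathbf y|_{S_j}))_{j\le m}$. Every $(r-1)$-restriction of $f$ has size at most $R^{r-1}\sigma^2\le\sigma^4$. If $G$ were not a generator for $\mathcal C(m,\sigma)$, Lemma 2.4 would give an annihilator of $f$ of size at most $\sigma^5\le B$. So $G$ is a generator. By Observation 2.2(4), so is $G^q$, and $L(G^q)\le B^{c^2}$.

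**The list.** Include the map $G^q$ for every $f$ obtainable by fewer than $K$ cuts. There are at most $\sigma^K$ such maps. ∎

*Proof of Lemma 3.2.* Let $\nu$ be the least integer with $R:=2^{2^\nu}\ge\sigma$. Then $R<\sigma^2$ and $\nu\ge K(K+m)$. Since $s$ is large, we also have $K2^{K^2}\le\sigma$.

**Splitting exponents.** For $0\le a<\nu$, put $\rho_a=2^{2^a}$. As $U$ ranges over the subsets of $\{0,\dots,\nu-1\}$, the product $\rho_U=\prod_{a\in U}\rho_a$ takes each power of two below $R$ exactly once. For a set $I$ of indices, let $\mathcal E_I$ be the set of sums of distinct numbers $\rho_U$ with $U\subseteq I$. For the full index set, $\mathcal E_I=\{0,\dots,R-1\}$.

Given $J=\{a_1<\dots<a_K\}\subseteq I$ and $u\in\{0,1\}^K$, write $\rho_J^u=\rho_{a_1}^{u_1}\cdots\rho_{a_K}^{u_K}$. By uniqueness of binary expansions, each $e\in\mathcal E_I$ has a unique expression
$$e=\sum_{u\in\{0,1\}^K}e_u\,\rho_J^u\qquad\text{with all }e_u\in\mathcal E_{I\setminus J}.$$
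Suppose all exponents in $f(t_1,\dots,t_\kappa)$ lie in $\mathcal E_I$. Define its *split* $f_J(\mathbf y)$ by replacing $t_l^e$ with $\prod_uy_{l,u}^{e_u}$ in each term. The split has $2^K\kappa$ variables, exponents in $\mathcal E_{I\setminus J}$, and the same number of terms as $f$. The substitution $y_{l,u}=t_l^{\rho_J^u}$ recovers $f$.

The key fact is that reassembling along a different set produces few exponents. If $J'\subseteq I\setminus J$ has size $K$, then
$$\Bigl|\Bigl\{\sum_ue_u\rho_{J'}^u\ :\ e_u\in\mathcal E_{I\setminus J}\Bigr\}\Bigr|\le2^{(K+1)(3/4)^K2^{|I|}}.\tag{2}$$
To see this, expand such a sum as a formal polynomial in the $\rho_a$ with $a\in I\setminus J$. Its degree in $\rho_a$ is at most two for $a\in J'$, and at most one otherwise. So there are $3^K2^{|I|-2K}$ possible monomials. Each $u$ contributes at most $1$ to each coefficient, so a coefficient has at most $2^K+1\le2^{K+1}$ possible values. This proves (2). Each of these sums is less than $R^2$, since $e_u<R$ and $\sum_u\rho_{J'}^u<R$.

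**Variable reduction.** For $0\le h<K$, a *state at level $h$* is a pair $(f,I)$ such that $|I|=\nu-Kh$, the polynomial $f$ has $\kappa=K2^{Kh}$ variables, and all its exponents lie in $\mathcal E_I$. Note that $\kappa2^{|I|}=K2^\nu$. Divide the first $Km$ elements of $I$ into consecutive blocks $J_1,\dots,J_m$ of size $K$, and put
$$G_f=(f_{J_1},\dots,f_{J_m}).$$
This map has at most $K2^{K^2}$ variables and degree less than $\sigma^3$.

*Claim.* If $f$ is $B$-hard, then $G_f$ is a generator for $\mathcal C(m,\sigma)$.

Suppose instead that $C\circ G_f=0$ for a nonzero $C\in\mathcal C(m,\sigma)$. By Lemma 2.4, some $f_{J_i}$ has an annihilator
$$A(\mathbf y,x)=C(f_{J_1},\dots,f_{J_{i-1}},x,a_{i+1},\dots,a_m).$$
Choose a point $\beta$ with $A(\beta,x)\ne0$, and substitute
$$y_{l,u}=(1-\tau+\tau\beta_{l,u})\,t_l^{\rho_{J_i}^u}.$$
Let $A^*(\tau,\mathbf t,x)$ and $f^*(\tau,\mathbf t)$ be the images of $A$ and $f_{J_i}$. Then
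$$A^*(1,\mathbf 1,x)\ne0,\qquad A^*(\tau,\mathbf t,f^*)=0,\qquad f^*(0,\mathbf t)=f(\mathbf t).$$
Let $A_0(\mathbf t,x)$ be the lowest nonzero coefficient of $A^*$ as a polynomial in $\tau$. Divide the middle identity by the corresponding power of $\tau$ and set $\tau=0$. This shows that $A_0$ is an annihilator of $f$.

We now bound its size. Fix $\tau$ to any constant, and let $j<i$. Apply (2) with $J=J_j$ and $J'=J_i$ to each of the $\kappa$ variables. The number of terms in the image of $f_{J_j}$ is at most
$$2^{(K+1)(3/4)^K\kappa2^{|I|}}=R^{K(K+1)(3/4)^K}\le R<\sigma^2,$$
where we used $K\ge23$. Its degree is less than $\kappa R^2\le\sigma^5$, so its size is at most $\sigma^7$. Hence every specialization of $\tau$ in $A^*$ has size at most $\sigma^8$.

The degree of $A^*$ in $\tau$ is less than $\sigma^4$. By interpolation, $A_0$ is a linear combination of $\sigma^4$ such specializations. Thus $L(A_0)\le2\sigma^{12}\le B$. This contradicts the hardness of $f$ and proves the claim.

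**Adjusting the hardness.** Start at level $0$ with $f=P^{[R]}$ and the full index set. By (P1) and (P2), this is a state and $f$ is $B$-hard. As long as some split $f_{J_j}$ is $B^c$-hard, cut that split, replace $f$ by a $B$-hard piece of it, and replace $I$ by $I\setminus J_j$.

Each move raises the level by one and performs one cut, so the process stops after fewer than $K$ moves. At the final state, $G_f$ is a generator and none of its coordinates is $B^c$-hard. For $q=q_{B^c}$, Observation 2.2(4) and Corollary 2.6(1) show that $G_f^q$ is a generator of size at most $B^{c^2}$.

**The list.** Each move chooses one of $m$ splits and one of $\sigma$ pieces. Include $G_f^q$ for every sequence of fewer than $K$ such choices. This gives at most $(m\sigma)^K\le\sigma^{3K}$ maps. ∎

*Proof of Lemma 3.3.* Let $Q=P^{[s]}$, regarded as a polynomial in $z_1,\dots,z_K$.

**Construction of the hitting set.** For each nonempty $V\subseteq[K]$, take the design $S_1,\dots,S_{K^7}$ of Lemma 2.3(2) with $k=|V|$. Define a map $G_V(\mathbf w,\mathbf y)$ whose $j$-th coordinate is $Q$ with $\mathbf y|_{S_j}$ in the positions $V$ and $\mathbf w$ in the other positions. This map has at most $18K$ variables and individual degree less than $s$.

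Let $H$ be the union, over all $V$, of the images under $G_V$ of a grid of side $\sigma^2$. Then $|H|\le2^K\sigma^{36K}$.

Suppose a nonzero $C\in\mathcal C(K^7,\sigma)$ vanishes on $H$. Each $C\circ G_V$ has individual degree less than $\sigma^2$, so it is identically zero by Lemma 1.1.

**Reconstructing $Q$.** Put $k_h=\max(2K\cdot2^{-2^h},K^{1/4})$ for $0\le h<\lambda$, and put $k_\lambda=28$. Then $k_0=K$ and $k_{\lambda-1}=K^{1/4}$. For $h<\lambda$, Lemma 2.3(2) shows that whenever $|V|\le k_h$, the design for $V$ has intersections of size at most $k_{h+1}$.

Let $q=q_{\sigma^3}$. We prove by downward induction on $h$ that every $k_h$-restriction $f$ of $Q$ satisfies
$$L\bigl(f^{q^{\lambda-h}}\bigr)\le\sigma^{c_2(\lambda-h+1)}.\tag{3}$$
For $h=\lambda$, expanding into monomials gives $L(f)\le s^{28}\cdot28s\le\sigma^{30}$.

Now let $h<\lambda$. We may assume that $f$ is nonconstant, and we let $V$ be its set of unfixed variables. In the identity $C\circ G_V=0$, set $\mathbf w$ to the constants that define $f$. Lemma 2.4(2) gives an annihilator $A$ of $f$, obtained by feeding $C$ with $x$, constants, and $k_{h+1}$-restrictions of $Q$. Both $A$ and $f$ have degree at most $\sigma Ks\le\sigma^3$.

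Put $q'=q^{\lambda-h-1}$. The $q'$-th power of each input to $C$ has size at most $\sigma^{c_2(\lambda-h)}$. For the restrictions this is the induction hypothesis, and for $x$ it follows from $q\le\sigma^3$. By Lemma 2.5 and Observation 2.2(3),
$$L(f^{qq'})\le\sigma^{3c_0}L(A^{q'})\le\sigma^{3c_0+1+c_2(\lambda-h)}.$$
This proves (3).

At $h=0$ we obtain $L(Q^{q^\lambda})\le\sigma^{c_2(\lambda+1)}\le S$, where $q^\lambda\le\sigma^{3\lambda}\le S$. This contradicts (P2). ∎

## 4 Finer analysis of the main result

We check the running time of the construction and then prove the lower bound on its exponent.

### 4.1 Algorithm for generating the hitting set

On input $s$, the algorithm does the following.

1. Compute a $(g,s^b)$-source $P$ by Lemma 2.8. This makes one call to the assumed construction.
2. Enumerate all cuts and splits needed for the five lists.
3. Construct the set $H$ of Lemma 3.3. Its designs have constant size and are found by exhaustive search.
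4. Apply every composition of five listed maps to every point of $H$.

The algorithm never tests hardness. The choices that depend on hardness occur only in the analysis.

**Bit complexity.** Each list has polynomial length, and each map has polynomial degree and polynomially many terms. In characteristic zero, Gaussian elimination gives $P$ rational coefficients of polynomial bit-length. All coefficients of the maps are coefficients of $P$. We use grids of small integers, and each output passes through six maps, so all bit-lengths remain polynomial.

In characteristic $p$, we work in the finite field containing the coefficients of $P$, where Frobenius powers and roots take polynomial time. If that field has fewer than $\sigma_5^2$ elements, we find a large enough extension by exhaustive search. In both cases the total time is polynomial in $s$.

### 4.2 The exponent is nearly optimal

*Proof of Theorem 1.3.* Put $\theta=1/\gamma$.

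**The model.** Extend formulas by allowing *table gates*. A table gate has fan-in $t\ge2$ and computes an arbitrary multilinear polynomial in its inputs. A leaf has cost $1$. The cost of an ordinary gate is the sum of the costs of its children. The cost of a table gate is $2^{\theta t}$ times that sum. Let $L(f)$ be the least cost of an extended formula for $f$.

The degree is at most the number of leaves, which is at most the cost. Replacing leaves by extended formulas of cost at most $s'$ multiplies the cost by at most $s'$. Applying Frobenius to all constants and tables preserves the cost. So the model is natural.

**Many variables need large hitting sets.** Let $H$ be a hitting set for $\mathcal C(s,s)$ of size $M$. For large $s$ we have $M\ge2$, and we may assume that $M\le s^\gamma$. Put $t=\lfloor\log M\rfloor+1=O(\log s)$. Since $2^t>M$, some nonzero multilinear polynomial in the first $t$ variables vanishes on $H$. One table gate computes it. Therefore
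$$s<t\,2^{\theta t}\le t\,(2M)^\theta,$$
which gives $M\ge s^{\gamma-o(1)}$.

**Few variables admit small hitting sets.** Consider an $n$-variate extended formula of cost at most $s$, and put $Y=s^{(n-1)/(1+\theta n)}$. Call a table gate *large* if $2^t>Y$. Let $\ell_1,\ell_2,\dots$ be the numbers of leaves below the topmost large gates. Each of these leaves contributes at least $Y^\theta$ to the cost, so $\sum_i\ell_i\le s/Y^\theta$.

The subformula at the $i$-th such gate computes a polynomial of degree at most $\ell_i$, which has at most $(2\ell_i)^n$ coefficients. The rest of the formula has at most $s$ constant leaves, and at most $s$ tables with at most $Y$ entries each. There are finitely many shapes of formula. Hence $\mathcal C(n,s)$ lies in a variety $X$ of polynomials over $\overline{\mathbb F}$ with
$$\dim X\le s+sY+2^n(s/Y^\theta)^n=O\bigl(s^{n(1+\theta)/(1+\theta n)}\bigr).$$

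A standard dimension argument, going back to [HS80], gives a hitting set of size $\dim X+1$. Choose a nonzero polynomial in each irreducible component of $X\setminus\{0\}$, and choose a point of $\mathbb F^n$ at which none of them vanishes. Requiring vanishing at this point lowers the dimension of every component. After at most $\dim X+1$ repetitions, no nonzero polynomial remains.

Finally,
$$\frac{n(1+\theta)}{1+\theta n}<n-\epsilon\quad\Longleftrightarrow\quad\gamma<\frac{n(n-1-\epsilon)}{\epsilon},$$
which proves the assertion for (a). For (b), take $n=k$ and $s=d^{1+\delta}$. The hitting set then has $o(d^k)$ points provided that $(1+\delta)(1+\theta)<1+\theta k$. This is equivalent to $\gamma<(k-1-\delta)/\delta$. ∎

## 5 Open problems

- Can the exponent in Theorem 1.2 be made $O(g)$? The extra factor comes only from the depth of the recursion in Lemma 3.3.
- In positive characteristic, hypothesis (b) costs an additional factor of $k$ in Lemma 2.8. Is this loss necessary?
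- Theorem 1.3 uses a specially constructed model. For actual formulas or circuits, does a nontrivial explicit hitting set imply one of size $s^C$ for an absolute constant $C$?
- Does the hypothesis for formulas give polynomial-size hitting sets for general circuits?
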